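\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\g{\mathfrak g}
\def\Uq{U_q(\hat{\mathfrak g})}\def\cL{\mathcal L}\def\cA{\mathcal A}
\def\cM{\mathcal M}\def\cB{\mathcal B}\def\bH{\mathbf H}\def\bW{\mathbf W}
\def\bT{\mathbf T}\def\sa{\mathsf a}\def\sbb{\mathsf b}\def\scc{\mathsf c}
\def\sd{\mathsf d}\def\su{\mathsf u}\def\sv{\mathsf v}\def\sw{\mathsf w}
\def\sK{\mathsf K}\def\sY{\mathsf Y}\def\sr{\mathsf r}\def\sR{\mathsf R}
\def\<{\langle}\def\>{\rangle}
\def\Res{\operatorname{Res}}\def\Sym{\operatorname{Sym}}
\def\End{\operatorname{End}}\def\Hom{\operatorname{Hom}}
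\newcommand{\no}[1]{{:}\,#1\,{:}}
\begin{document}

\begin{center}
{\Large\bf Deformed $\mathcal W$-algebras as Drinfeld--Sokolov reductions of quantum affine algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For every finite-dimensional simple Lie algebra $\g$ we construct a Whittaker model for the quantum affine algebra $\Uq$ at generic level. We prove that the local fields which commute with $\Uq$ on this model form exactly the deformed $\mathcal W$-algebra of Frenkel and Reshetikhin. This realizes that algebra, in all types, as a Drinfeld--Sokolov reduction of $\Uq$, in the endomorphism algebra form of the reduction. The construction rests on vertex operators on quantum $\beta\gamma$-systems, indexed by the finite-dimensional modules of the quantum loop algebra.
\end{abstract}

\section{Introduction}

A standing task in the theory of vertex algebras, going back to Frenkel and Jing \cite{FJ}, is to give quantum affine algebras a vertex-algebraic theory as complete as that of affine Lie algebras. Its first part, which is to find the right objects, has been largely carried out. Etingof and Kazhdan \cite{EK} introduced quantum vertex operator algebras. Li \cite{Li} introduced $\phi$-coordinated quasi modules, showed that the Drinfeld currents on a highest weight module generate a weak quantum vertex algebra, and worked out a quantum $\beta\gamma$-system as an example. Ko\v zi\'c \cite{Koz} and Kong \cite{Kon} then related restricted modules to $\phi$-coordinated modules of explicit $\hbar$-adic quantum vertex algebras. The second part is to transfer the constructions for which affine vertex algebras are used. Foremost among these is the Drinfeld--Sokolov reduction \cite{FF1}, which produces $\mathcal W$-algebras.

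The expected outcome of such a reduction has long been available. After the type $A$ case was found in \cite{SKAO}, \cite{FF2}, \cite{AKOS}, Frenkel and Reshetikhin \cite{FR2} defined a deformed $\mathcal W$-algebra $\bW_{q,t}(\g)$ for every simple $\g$. They used free fields and a two-parameter Cartan matrix introduced for the purpose. Its relation to $\Uq$ was studied at the critical level in \cite{FR1}, and a Poisson version of the reduction was given in \cite{FRS}, \cite{SS}. Sevostyanov \cite{Se} defined a quantum reduction over formal power series, and matched it with the free field definition for $\g=\mathfrak{sl}_2$. Recent work concerns inverse reduction in type $A$ \cite{BBF} and the construction of fields in $\bW_{q,t}(\g)$ \cite{As}. As far as we know, $\bW_{q,t}(\g)$ has not been obtained as a reduction of $\Uq$ for general $\g$.

In this paper we do this for all simple $\g$. We construct a module $\mathbb W$ for $\Uq$, which we call the Whittaker model. We prove (Theorem \ref{main}) that at level $k$ a quantum Miura map identifies the local fields on $\mathbb W$ commuting with $\Uq$ with $\bW_{q,t}(\g)$, where $t=q^{-r^\vee(k+h^\vee)}$. The parameters $q,t$ are generic complex numbers, not formal ones.

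Let us say in which sense this is a reduction. Following Kostant \cite{Kos}, the finite $\mathcal W$-algebra can be viewed as the algebra of invariant differential operators on Whittaker functions on the group. In the affine case one reduces the chiral differential operators on the group with respect to the right action. The $\mathcal W$-algebra then appears as the commutant of the left action, which has the dual level \cite{Ar}. On the big cell, the left action is the Wakimoto action with one exponential added to each Chevalley current $f_i$ (cf.\ \cite{FS}). It is this picture that we quantize. We do not construct a BRST complex, and we do not compare our definition with the homological one of \cite{Se}.

The construction has three steps. First, for a reduced expression of the longest Weyl group element, we attach to every finite-dimensional module $V$ of the quantum loop algebra a matrix $\cL_V(z)$ of fields on a product of quantum $\beta\gamma$-systems. This is a loop version of Soibelman's representations of quantized function algebras \cite{So}. Ratios of entries near two corners of $\cL_V(z)$ give four families of currents. In the finite-dimensional setting such ratios were used by Kuniba, Okado and Yamada \cite{KOY}.

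Second, these currents allow one to induce from half of $\Uq$ to all of it. Inducing from the zero action gives Wakimoto modules, of the kind found for $\mathfrak{sl}_n$ in \cite{AOS}. Inducing from currents which are single vertex operators gives $\mathbb W$. These currents play the role of the Coxeter characters of \cite{Se}, and the matrix of Frenkel and Reshetikhin is just what makes them satisfy the Drinfeld relations.

Third, commutation with $\Uq$ becomes a twisted trace equation on a shuffle algebra. This equation has a formal solution for any initial term, and we show that the solution is finite when the initial term commutes with the screening operators.

The sections are arranged as follows. In Section 2, we state the known results that we use. In Section 3, we construct the operators $\cL_V(z)$. In Section 4, we derive the four families of currents and the induction theorem. In Section 5, we recall $\bW_{q,t}(\g)$ and define the Whittaker model. In Section 6, we prove the reduction theorem.

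\section{Currents and quantum loop algebras}

In this section we fix notation and collect the results that we take from the literature.

Let $\g$ have Cartan matrix $(a_{ij})$, coprime symmetrizers $d_i$, and $b_{ij}=d_ia_{ij}=(\alpha_i,\alpha_j)$. Let $r^\vee=\max d_i$, let $h^\vee$ be the dual Coxeter number, and write $w_0\alpha_i=-\alpha_{i^*}$. We fix complex numbers $q$ and $t=q^{\varkappa}$ which are algebraically independent over $\mathbb Q$. Set
$$q_i=q^{d_i},\quad \dot q_i=q_i-q_i^{-1},\quad \tau=q^{r^\vee h^\vee},\quad \gamma=(t\tau)^{-1},\quad p=\gamma^2\tau^2=t^{-2},$$
$$g_{ij}(x)=\frac{q^{b_{ij}}x-1}{x-q^{b_{ij}}}=g_{ij}(1/x)^{-1},\qquad \theta_i(x)=\frac{q_ix-q_i^{-1}}{x-1}.$$
Then $g_{ii}(x)=\theta_i(x)/\theta_i(1/x)$ and $\theta_i(1/x)=\theta_i(x/q_i^2)^{-1}$. For a rational function $\rho$ regular at $\infty$ and $0$, we denote its expansions at these points by $\rho^+$ and $\rho^-$, and we set $\{\rho\}=\rho^+-\rho^-$. Thus $\{\theta_i(x)\}=\dot q_i\delta(x)$, where $\delta(x)=\sum_{n\in\Z}x^n$.

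A \emph{field} on $W=\bigoplus_{d\ge0}W_d$ is a series $X(z)=\sum X_nz^{-n}$ with $X_nW_d\subset W_{d-n}$. It is \emph{annihilating} (resp.\ \emph{creating}) if $X_n=0$ for $n<0$ (resp.\ $n>0$). A product of fields is \emph{regular} if its matrix elements are Laurent polynomials. We write $X(z)Z(w)\sim\rho(z/w)Z(w)X(z)$ if equality holds after multiplication by a nonzero polynomial in $z/w$. If $X$ is annihilating or $Z$ is creating, then $Z(w)X(z)$ is regular, so the relation holds exactly with $\rho$ expanded in $w/z$.

\begin{de}
A family of series $X_i(z)$ is \emph{of type $\pm$} if
\begin{equation}\label{quad}
(z-q^{\pm b_{ij}}w)X_i(z)X_j(w)=(q^{\pm b_{ij}}z-w)X_j(w)X_i(z)
\end{equation}
and, for $i\ne j$ and $m=1-a_{ij}$,
$$\Sym_w\sum_{k=0}^m(-1)^k\binom mk_{q_i}X_i(w_1)\cdots X_i(w_k)X_j(z)X_i(w_{k+1})\cdots X_i(w_m)=0.$$
We write $\cA=\tilde\cA/\mathcal I$ for the algebra generated by the coefficients of a family $x_i(y)$ of type $+$, with $\tilde\cA$ the free algebra.
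\end{de}

\begin{prop}\label{known}
{\rm (a) (\cite{E}, \cite{DJ})} For fields satisfying \eqref{quad}, the normalized products
$$\prod_{a<b}(w_a-q^{\pm b_{i_ai_b}}w_b)\,X_{i_1}(w_1)\cdots X_{i_n}(w_n)$$
are regular. The Serre relations hold if and only if the normalization of $X_j(z)X_i(w_1)\cdots X_i(w_m)$ vanishes on the wheel $w_a=q^{\mp b_{ij}}q_i^{\mp2(a-1)}z$.

{\rm (b) (\cite{NT})} For $\beta=\sum\beta_i\alpha_i$, take $\beta_i$ variables of each color $i$, and let $\Sym_\beta$ be the ring of color-symmetric Laurent polynomials in them. The map $x_i(y)\mapsto\delta(w/y)$ identifies $\cA_\beta$ with the $\Sym_\beta$-module of color-symmetric functions $r/\prod(w_a-w_b)$. Here the product is over pairs of different colors, and $r$ is a Laurent polynomial vanishing on all wheels. Multiplication is the shuffle product with kernel $\zeta_{ij}(x)=(x-q^{-b_{ij}})/(x-1)$.

{\rm (c)} If $X,X'$ are of type $-$ and $X_i(z)X_j'(w)=g_{ij}^+(z/w)^{-1}X_j'(w)X_i(z)$, then $X+X'$ is of type $-$.
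\end{prop}

Part (c) says that the Drinfeld coproduct respects the defining relations; see \cite{E}.

A restricted $\Uq$-module of \emph{level $\gamma$} (so $\gamma=q^{r^\vee k}$) is given by fields $E_i$ of type $+$, fields $F_i$ of type $-$, commuting annihilating fields $\Psi_i^+$ and commuting creating fields $\Psi^-_i$. They are subject to $\Psi_i^+(\infty)\Psi_i^-(0)=1$ and
\begin{gather}
\Psi_i^\pm(z)E_j(w)\sim g_{ij}(z/w)E_j(w)\Psi_i^\pm(z),\notag\\
\Psi_i^\pm(z)F_j(w)\sim g_{ij}(\gamma^{\mp1}z/w)^{-1}F_j(w)\Psi_i^\pm(z),\notag\\
\Psi_i^+(z)\Psi_j^-(w)\sim\frac{g_{ij}(z/w)}{g_{ij}(z/\gamma^2w)}\Psi_j^-(w)\Psi_i^+(z),\label{drin}\\
[E_i(z),F_j(w)]=\delta_{ij}\dot q_i^{-1}\bigl(\delta(\gamma w/z)\Psi_i^+(z)-\delta(w/\gamma z)\Psi_i^-(z)\bigr).\notag
\end{gather}
This is Drinfeld's presentation \cite{Be}, with the arguments of $\Psi^\pm$ rescaled.

The quantum loop algebra $U$ has currents $x_i^+,x_i^-,\phi_i^\pm$ obeying the same relations with $\gamma=1$. Its modules are always finite-dimensional and of type 1. On such a module $V$, the series $\phi_i^\pm$ are the expansions of one rational function $\phi_i$, whose eigenvalues form the \emph{$\ell$-weights}. On $V(z)$ the currents act by $x_i^\pm(y/z)$ and $\phi_i^\pm(y/z)$. The Drinfeld coproduct
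$$\Delta\phi^\pm=\phi^\pm\otimes\phi^\pm,\quad \Delta x^+=x^+\otimes1+\phi^-\otimes x^+,\quad \Delta x^-=x^-\otimes\phi^++1\otimes x^-$$
defines an action $\Delta_{VX}$ on $V(z)\otimes X(w)$ by rational functions, expanded in $w/z$. We need three facts.

(F1) (\cite{KT}, \cite{EKP}) We have $\Delta_{VX}(u)=J\Delta^{\rm st}(u)J^{-1}$. The standard action $\Delta^{\rm st}(u)$ is a Laurent polynomial in $z,w$. The series $J-1$ strictly lowers the weight in $V$ and raises the weight in $X$ by the same amount.

(F2) There is an invertible series $\mathcal R$ in $w/z$, built from the modes of the $\phi_i^\pm$, with
$$\mathcal R(x_i^\pm\otimes1)\mathcal R^{-1}=x_i^\pm\otimes(\phi_i^+)^{\mp1},\qquad \mathcal R(1\otimes x_i^\pm)\mathcal R^{-1}=(\phi_i^-)^{\pm1}\otimes x_i^\pm.$$
It is the abelian factor of the universal $R$-matrix \cite{KT}. Hence $\Delta_{VX}(u)\mathcal R=\mathcal R\Delta_{XV}(u)$, once the right side is flipped and re-expanded in $w/z$.

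(F3) Let $V_i$ be the irreducible module whose top vector $v$ has $\ell$-weight $(\theta_i(y)^{\delta_{ij}})_j$. By \cite[Lemma 6.8]{FM}, its bottom vector $\bar v$ has $\ell$-weight $(\theta_i(y/\tau)^{-\delta_{i^*j}})_j$. With $\tau_i=\tau q_i^{-2}$ we have
$$x_i^-(y)v=\delta(y)v',\qquad x_{i^*}^+(y)\bar v=\delta(y/\tau_i)\bar v',$$
where $v'$ and $\bar v'$ span their weight spaces.

\section{The quantum $\beta\gamma$-system and its $L$-operators}

In this section we attach a matrix of free fields to every $U$-module. We begin with $\g=\mathfrak{sl}_2$, dropping the index $i$.

Take oscillators with $[\chi_m,\chi_{-m}]=m=-[\varphi_m,\varphi_{-m}]$. Put
$$\varphi_-(z)=\sum_{m>0}\varphi_{-m}z^m/m,\qquad \varphi_+(z)=-\sum_{m>0}\varphi_mz^{-m}/m,$$
and likewise for $\chi$. Let $\mathcal F$ be the tensor product of their Fock space with $\C[\mathsf e^{\pm1}]$, and let $N=\mathsf e\,\partial/\partial\mathsf e$. Define
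\begin{gather*}
a(z)=\mathsf e\,e^{(\varphi+\chi)_-(z)}e^{(\varphi+\chi)_+(z)},\qquad b(z)=q^Ne^{\varphi_+(z)-\varphi_+(q^2z)},\\
c(z)=-q^{N+1}e^{\varphi_-(z)-\varphi_-(q^2z)},\qquad d(z)=a(q^2z)^{-1}+c(z)a(z)^{-1}b(z).
\end{gather*}
These are the fields of \cite{AOS} in another normalization. Each of $a,b,c$ commutes with itself, and
\begin{gather}
b(y)a(z)=\theta^+(y/z)a(z)b(y),\qquad a(z)c(w)=\theta^-(w/z)c(w)a(z),\notag\\
b(y)c(w)=\theta^+(y/w)\theta^-(w/y)c(w)b(y).\label{abc}
\end{gather}
Let $\eta(x)=x^Ne^{\chi_-(x)}e^{\chi_+(x)}$ and $\cB=\ker\Res_x\eta(x)$. By \cite{FMS}, $\cB$ is the Fock space of the usual $\beta\gamma$-system. Its character with respect to $N$ and the degree is
$$\prod_{m\ge0}(1-\mathsf e s^m)^{-1}\prod_{m\ge1}(1-\mathsf e^{-1}s^m)^{-1}.$$

The space $\cB$ is stable under $a,b^{\pm1},c^{\pm1},d$. Indeed, $\eta$ commutes with $b$ and $c$, and $\eta(x)a(z)=-za(z)\eta(x)$. If $d'$ is obtained from $d$ by replacing $a(z)$ with $-za(z)$, then
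$$\Res_x\bigl(\eta(x)d(z)-d'(z)\eta(x)\bigr)=\mathsf e^{-1}\bigl((q^2z)^N-z^Nq^{2N}\bigr)\no{e^{-\varphi(q^2z)}}=0.$$

Let $\mathbb V_n=V_1(z_1)\otimes\cdots\otimes V_1(z_n)$, over $\C(z_1,\dots,z_n)$. Put $K=\phi^+(\infty)=q^H$. Let $U^{(n)}$ be the quotient of $U$ by $\prod_{|l|\le n}(K-q^l)$, with weight idempotents $1_l$.

\begin{lem}\label{dense}
An element of $U^{(n)}$ which acts as zero on $\mathbb V_0,\dots,\mathbb V_n$ is zero.
\end{lem}

\begin{proof}
By induction it lies in the kernel of $U^{(n)}\to U^{(n-1)}$, which is $U^{(n)}1_nU^{(n)}$. We use the structure of the global Weyl module $U^{(n)}1_n$ from \cite{CP}. The ring $1_nU^{(n)}1_n$ is the ring of symmetric Laurent polynomials in $z_1,\dots,z_n$, acting on the top vector of $\mathbb V_n$ by multiplication. Over this ring, $U^{(n)}1_n$ is generated by $2^n$ elements $u_r$, and symmetrically $1_nU^{(n)}$ by $2^n$ elements $u'_s$. So our element has the form $\sum u_r\lambda_{rs}u_s'$. Since $\mathbb V_n$ is absolutely irreducible of dimension $2^n$, the operators $u_ru_s'$ on it are linearly independent. Hence all $\lambda_{rs}$ vanish.
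\end{proof}

Define $p_m\in U$ for $m\ne0$ by
$$\phi^\pm(y)=K^{\pm1}\exp\sum_{m>0}\frac{1-q^{\mp2m}}{m}p_{\pm m}y^{\mp m}.$$
Let $a[\phi]$ be obtained from $a(z)$ by replacing $\mathsf e$ with $\mathsf e^H$ and each $z^m$ in the exponents with $p_m$. By Proposition \ref{known}(b) in rank one, there are linear maps $x^\pm[\cdot]$ from symmetric Laurent polynomials to $U$ such that, for every Laurent polynomial $Q$,
$$x^\pm\Bigl[\Sym\Bigl(Q\prod_{a<b}\theta\bigl((y_a/y_b)^{\pm1}\bigr)\Bigr)\Bigr]=\text{constant term of }Q\,x^\pm(y_1)\cdots x^\pm(y_m).$$
For $\kappa$ in the Cartan part of $U$, set $\mathsf O(P(y)\kappa Q(w))=x^-[P]\,\kappa\,x^+[Q]$. Define
\begin{equation}\label{Ldef}
\cL=\sum_{m,n\ge0}\mathsf O\Bigl(\prod_{l=1}^nc(w_l)\cdot a[\phi]\prod_{k=1}^ma(y_k)^{-1}\prod_{l=1}^na(w_l)^{-1}\cdot\prod_{k=1}^mb(y_k)\Bigr).
\end{equation}
On modules with bounded weights the sum is finite, and each matrix element of $\cL$ in $\mathcal F$ is an element of $U$. Evaluating on $V(z)$ gives an $\End V$-valued field $\cL_V(z)$. For instance $\cL_{V_1}=\left(\begin{smallmatrix}a&c\\ b&d\end{smallmatrix}\right)$.

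\begin{prop}\label{rankone}
We have $\Delta_{VX}(\cL)=\cL_V(z)\cL_X(w)$, and the entries of $\cL_V(z)$ preserve $\cB$. In $U^{(n)}$,
$$1_{-n}\cL1_n=\frac{(x_0^-)^n1_n}{[n]!}\prod_{l}b(z_l),\qquad 1_n\cL1_{-n}=\prod_lc(z_l)\,\frac{1_n(x_0^+)^n}{[n]!}.$$
\end{prop}

\begin{proof}
Apply $\Delta$ to a product of currents $x^-$ and move the factors $\phi^+$ to the right. Do the same for $x^+$, moving the factors $\phi^-$ to the left. One finds that $\Delta\mathsf O$ splits the variables into groups $y',w'$ for the first tensor factor and $y'',w''$ for the second, and inserts in the Cartan position
$$\frac{\prod\phi^-(w'')\otimes\prod\phi^+(y')}{\prod\theta^+(y'/y'')\prod\theta^-(w''/w')}.$$
Now multiply two terms of \eqref{Ldef} and restore the order $c,a,b$ by \eqref{abc}. The factors involving both $y'$ and $w''$ cancel, and the same expression remains. This proves the first assertion.

It follows that $\cL$ acts on $\mathbb V_n$ by $\cL_{V_1}(z_1)\cdots\cL_{V_1}(z_n)$. The other assertions therefore hold on every $\mathbb V_n$, and Lemma \ref{dense} gives them in general.
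\end{proof}

Now let $\g$ be arbitrary. Fix a reduced expression $w_0=r_{i_L}\cdots r_{i_1}$, and set $w_k=r_{i_k}\cdots r_{i_1}$ for $k\ge1$. Let $\beta_k=r_{i_1}\cdots r_{i_{k-1}}\alpha_{i_k}$, and let $U_i\subset U$ be the $\mathfrak{sl}_2$-subalgebra at node $i$. On $\cM=\cB^{\otimes L}$ define
$$\cL=\cL^{(L)}\cdots\cL^{(1)},$$
where $\cL^{(k)}$ is \eqref{Ldef} for $U_{i_k}$, with parameter $q_{i_k}$, acting in the $k$th factor. The $U_i$ are compatible with $\Delta$, so again
\begin{equation}\label{mult}
\Delta_{VX}(\cL)=\cL_V(z)\cL_X(w).
\end{equation}

Let $\mathcal P$ be the group of tuples $\psi=(\psi_i)$ with $\psi_i(y)=\prod_a\theta_i(y/a)^{n_{i,a}}$. It contains the $\ell$-roots $\boldsymbol\alpha_j=(g_{ij}(y))_i$. Chari's automorphisms \cite{Ch} of $\mathcal P$ are
$$(\Theta_i\psi)_j=\psi_j\prod_ag_{ji}(y/a)^{-n_{i,a}}.$$
Write $b[\psi_i](z)=\prod_ab(az)^{n_{i,a}}$, and likewise for $c$. Define
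$$\sK^+[\psi]=\prod_kb_k\bigl[(\Theta_{i_{k-1}}\cdots\Theta_{i_1}\psi)_{i_k}\bigr],\qquad \sK^-[\psi]=\prod_kc_k\bigl[(\Theta_{i_k}^{-1}\cdots\Theta_{i_1}^{-1}\psi)_{i_k}\bigr].$$
These fields are annihilating and creating respectively. They are invertible and multiplicative in $\psi$.

\begin{lem}\label{corner}
Suppose all weights of $X$ are $\le\lambda$ and $\dim X_\lambda=1$. Let $v,\bar v$ span $X_\lambda,X_{w_0\lambda}$, with $\ell$-weights $\psi,\bar\psi$. Then $\<\bar v|\cL_X|v\>$ and $\<v|\cL_X|\bar v\>$ are nonzero multiples of $\sK^+[\psi]$ and $\sK^-[\bar\psi]$.
\end{lem}

\begin{proof}
Let $v_0=v$, let $v_k$ span $X_{w_k\lambda}$, and let $U^+$ be generated by the $x_i^+$. The space $U^+v_k$ contains $v_{k-1}$. It is stable under $U_{i_k}$, because $x^-_{i_k}$ kills $v_k$. Hence $U_{i_k}\cdots U_{i_1}v\subset U^+v_k$, and all weights of this space are $\ge w_k\lambda$.

The weight of $v_{k-1}$ is the top of the $\alpha_{i_k}$-string of $X$ through $w_k\lambda$. So the $v_k$-component after step $k$ comes only from the $v_{k-1}$-component. Thus the first entry is $\prod_k\<v_k|\cL^{(k)}|v_{k-1}\>$. The $\ell$-weight of $v_k$ is $\Theta_{i_k}\cdots\Theta_{i_1}\psi$ by \cite{Ch}, and Proposition \ref{rankone} gives the result. For the second entry start from $\bar v$.
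\end{proof}

Set $k_i^\pm=\sK^\pm[\boldsymbol\alpha_i^{-1}]$. The constant terms of these fields are multiples of $q^{\mp(\alpha_i,\sum N_k\beta_k)}$. We rescale $k_i^-$ so that $k_i^+(\infty)k_i^-(0)=1$.

\section{Four families of currents}

In this section we extract currents from the corners of $\cL$ and use them to construct $\Uq$-modules.

For $X=V_i$ put $(v_0,v_1)=(v,v')$ and $(\bar v_0,\bar v_1)=(\bar v,\bar v')$. Let
$$P_{kl}=\<\bar v_k|\cL_X|v_l\>,\qquad Q_{kl}=\<v_k|\cL_X|\bar v_l\>.$$
By Lemma \ref{corner}, $P_{00}$ is annihilating, $Q_{00}$ is creating, and both are invertible. So we may define fields
\begin{gather*}
\sa_i(z)=-\dot q_i^{-1}P_{01}(z)P_{00}(z)^{-1},\qquad \scc_{i^*}(\tau_iz)=\dot q_i^{-1}P_{10}(z)P_{00}(z)^{-1},\\
\sbb_{i^*}(\tau_iz)=-\dot q_i^{-1}Q_{00}(z)^{-1}Q_{01}(z),\qquad \sd_i(z)=\dot q_i^{-1}Q_{00}(z)^{-1}Q_{10}(z).
\end{gather*}

\begin{prop}\label{cov}
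Let $\cL=\cL_V(z)$ for any $V$. Evaluate $\sa_i,\sbb_i,\scc_i,\sd_i$ at $w$, and evaluate $x_i^\pm,\phi_i^\pm$ at $w/z$ on $V$. Then
\begin{align*}
&{\rm(A)}\ \ \cL\sa_i-\sa_i\cL\phi_i^+=\cL x_i^-,&&{\rm(B)}\ \ \sbb_i\cL-\cL\phi_i^-\sbb_i=\cL x_i^+,\\
&{\rm(C)}\ \ \cL\scc_i-\scc_i\phi_i^+\cL=x_i^-\cL,&&{\rm(D)}\ \ \sd_i\cL-\phi_i^-\cL\sd_i=x_i^+\cL.
\end{align*}
\end{prop}

\begin{proof}
Let $X=V_i$, placed at $w$, and take matrix elements in $X$ only. By (F1), $\<\bar v|\Delta_{VX}(u)|v\>$ is a Laurent polynomial, so re-expansion does not change it. Let $\sr,\bar\sr\in(\End V)[[z/w]]$ be the actions of $\mathcal R$ on $v\otimes V$ and $\bar v\otimes V$. By (F2),
\begin{equation}\label{star}
\<\bar v|\Delta_{XV}(u)|v\>\,\sr=\bar\sr\,\<\bar v|\Delta_{VX}(u)|v\>\qquad(u\in U).
\end{equation}
Taking for $u$ the matrix elements of $\cL$, we get $P_{00}\cL\sr=\bar\sr\cL P_{00}$ from \eqref{mult}.

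Next replace $u$ by $ux_{i,0}^-$. Let $\xi^\pm$ be the constant term in $y$ of $x_i^-(y/z)\theta_i^\pm(y/w)$, so that $\xi^+-\xi^-=\dot q_ix_i^-(w/z)$. We have $x_{i,0}^-\sr=\sr\xi^-$ and
$$\Delta_{XV}(x_{i,0}^-)|v\>=|v'\>\phi_i^++|v\>x_{i,0}^-,\qquad \Delta_{VX}(x_{i,0}^-)|v\>=|v'\>+|v\>\xi^+.$$
Therefore
$$P_{01}\cL\sr\phi_i^++P_{00}\cL\sr\xi^-=\bar\sr\bigl(\cL P_{01}+\cL P_{00}\xi^+\bigr).$$
Substitute $P_{01}=-\dot q_i\sa_iP_{00}$ and move $P_{00}$ to the right. All matrix elements are Laurent series in $z/w$, so we can cancel $\bar\sr$ and $P_{00}$. This gives (A).

For (C), replace $u$ by $x^-_{i^*,0}u$ in \eqref{star} and compute in the same way. The function $\theta_i(y/w)$ is then replaced by $\theta_i(\tau_iw/y)$, whose two expansions differ by $-\dot q_i\delta(y/\tau_iw)$.

For (B) and (D), note that $\<v|\Delta_{XV}(u)|\bar v\>$ is a Laurent polynomial by (F1). Hence
$$\<v|\Delta_{VX}(u)|\bar v\>\,\bar\sr'=\sr'\<v|\Delta_{XV}(u)|\bar v\>,$$
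where $\sr',\bar\sr'$ are the actions of $\mathcal R$ on $V\otimes v$ and $V\otimes\bar v$. Replace $u$ by $ux^+_{i^*,0}$, respectively by $x_{i,0}^+u$, and move $Q_{00}$ to the left.
\end{proof}

The next lemma plays the role of a Pl\"ucker relation.

\begin{lem}\label{pluck}
For $X=V_i$, the rational functions $P_{01}(z)P_{10}(w)$ and $Q_{10}(z)Q_{01}(w)$ have no pole at $w=q_i^2z$. Their values there are nonzero multiples of $k_i^+(z)P_{00}(z)P_{00}(w)$ and $k_{i^*}^-(\tau z)^{-1}Q_{00}(z)Q_{00}(w)$.
\end{lem}

\begin{proof}
Let $\lambda=2\omega_i-\alpha_i$. The weight spaces $\lambda$ and $w_0\lambda$ of $X\otimes X$ are two-dimensional, and $J$ fixes $v'\otimes v$ and $\bar v\otimes\bar v'$. We have
\begin{align*}
\Delta(x_{i,n}^-)(v\otimes v)&=w^nv\otimes v'+z^n\theta_i(z/w)v'\otimes v,\\
\Delta(x_{i^*,0}^+)(\bar v\otimes\bar v)&=\bar v'\otimes\bar v+\theta_i(z/w)\bar v\otimes\bar v'.
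\end{align*}
The operator $J^{-1}$ takes these vectors to Laurent polynomials. So on both weight spaces the off-diagonal entry of $J$ differs from $\theta_i(z/w)$ by a Laurent polynomial. In particular it has no pole at $w=q_i^2z$, where $\theta_i(z/w)=0$.

Let $M$ be the standard tensor product at this point, and let $M'=U(v\otimes v)$. Then $M'_\lambda$ is spanned by $J^{-1}(v\otimes v')$. By Weyl symmetry, $M'$ contains $\bar v\otimes\bar v$ and $M'_{w_0\lambda}$ is a line. This line is spanned by $J^{-1}(\bar v'\otimes\bar v)$.

Hence Lemma \ref{corner} applies to $M/M'$, with extreme vectors $v'\otimes v$ and $\bar v\otimes\bar v'$. By \eqref{mult}, our two products are its corner entries. The $\ell$-weights of these vectors differ from those of $v\otimes v$ and $\bar v\otimes\bar v$ by $\boldsymbol\alpha_i(y/z)^{-1}$ and $\boldsymbol\alpha_{i^*}(y/\tau z)$. The lemma follows.
\end{proof}

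For constants $\lambda_i\ne0$, to be fixed below, set
$$e_i=\sa_i,\qquad f_i^-=k_i^-\sbb_i,\qquad f_i^+(w)=\lambda_i\scc_{i^*}(\tau w),\qquad s_i(w)=\lambda_i^{-1}\sd_{i^*}(\tau w).$$

\begin{prop}\label{rels}
{\rm (a)} With $x=z/w$, we have $k_i^\pm(z)X_j(w)\sim\rho\,X_j(w)k_i^\pm(z)$ for the following $\rho$:
$$\begin{array}{c|ccccc}
X&e&\sbb&f^+&s&k^-\\ \hline
k^+&g_{ij}(x)&g_{ij}(x)^{-1}&g_{ij}(x)^{-1}&g_{ij}(x)&g_{ij}(x)/g_{ij}(\tau^2x)\\
k^-&g_{ij}(x)&g_{ij}(x)^{-1}&g_{ij}(x/\tau^2)^{-1}&g_{ij}(x/\tau^2)&1
\end{array}$$
{\rm (b)} For suitable $\lambda_i$ and some $\nu_j\ne0$, we have $[e_i(z),s_j(w)]=[\sbb_i(z),f_j^+(w)]=0$ and
\begin{gather}
[e_i(z),f_j^\pm(w)]=\delta_{ij}\dot q_i^{-1}\delta(z/w)k_i^\pm(z),\label{ef}\\
s_i(w)f_j^+(y)-g_{ij}^-(w/y)f_j^+(y)s_i(w)=\delta_{ij}\dot q_i^{-1}\delta(y/w),\label{sf}\\
[s_i(w),\sbb_j(y)]=\delta_{ij}\dot q_i^{-1}\nu_j\delta(y/\tau^2w)k_j^-(y)^{-1}.\label{sb}
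\end{gather}
{\rm (c)} The family $e$ is of type $+$, and the families $f^+,f^-,s$ are of type $-$.
\end{prop}

\begin{proof}
(a) Take the corner entries of (A)--(D) for $V=V_j(a)$. The exchange factors of $\sK^\pm[\psi](z)$ with $\sa_i(w),\sbb_i(w),\scc_i(w),\sd_i(w)$ are $\psi_i,\psi_i^{-1},\psi_i',(\psi_i')^{-1}$, evaluated at $w/z$. Here $\psi'$ is the $\ell$-weight at the other end of $V$. By (F3) it satisfies $\psi'_{i^*}(y)=\psi_i(\tau^{\mp1}y)^{-1}$. These relations are multiplicative in $\psi$, so they hold on all of $\mathcal P$. This gives the first four columns. The last column follows from them and \eqref{ef}.

(b) Take $V=V_j$. Since $x_i^+v=0$, relation (B) shows that $\sbb_i$ has the same exact exchange relation with $P_{00}$ and with $P_{10}$. Hence it commutes with $P_{10}P_{00}^{-1}$. In the same way (D) shows that $\sd_i$ commutes with $\sa_j$.

The entries $P_{00}$ and $P_{01}$ of (B) give
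$$\sbb_i(w)\sa_j(z)-g_{ij}^-(w/z)^{-1}\sa_j(z)\sbb_i(w)=-\delta_{ij}\dot q_i^{-1}\delta(z/w).$$
Multiplying on the left by $k_i^-(w)$, we obtain \eqref{ef} for $f^-$. Similarly, the entries $P_{00}$ and $P_{10}$ of (D) give \eqref{sf}.

Now take $V=V_i$. For $j\ne i$, relation (C) shows that $\scc_{j^*}$ commutes with $P_{00}$ and $P_{01}$, hence with $\sa_i$. For $j=i$, put $A=P_{01}P_{00}^{-1}$ and $C=P_{10}P_{00}^{-1}$. By (C),
$$(z-w)P_{0l}(z)C(w)=(q_iz-q_i^{-1}w)C(w)P_{0l}(z)\qquad(l=0,1).$$
Consequently
\begin{align*}
(q_iz-q_i^{-1}w)A(z)C(w)&=(q_iz-q_i^{-1}w)C(w)A(z)\\
&=(z-w)P_{01}(z)P_{10}(w)P_{00}(z)^{-1}P_{00}(w)^{-1}.
\end{align*}
By Lemma \ref{pluck}, $[A(z),C(w)]$ is a nonzero multiple of $\delta(w/q_i^2z)k_i^+(z)$. This is \eqref{ef} for $f^+$, and it fixes $\lambda_i$.

For $B=Q_{00}^{-1}Q_{01}$ and $D=Q_{00}^{-1}Q_{10}$, relation (D) gives in the same way
\begin{align*}
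(q_iz-q_i^{-1}w)D(z)B(w)&=(q_iz-q_i^{-1}w)B(w)D(z)\\
&=(z-w)Q_{00}(z)^{-1}Q_{00}(w)^{-1}Q_{10}(z)Q_{01}(w).
\end{align*}
It also shows that $\sd_j$ commutes with $B$ for $j\ne i$. So Lemma \ref{pluck} yields \eqref{sb}.

(c) In $V_j$ we have $x_j^-(y)v'=0$. For $i\ne j$ the vector $(y-q^{-b_{ij}})x_i^-(y)v'$ is killed by all $x_l^+$, so it vanishes. Given this, the entries $P_{00}$ and $P_{01}$ of (A) yield \eqref{quad} for $e$.

For the Serre relations, let $i\ne j$. Then $P_{00}$ commutes with $e_i$, so it suffices to treat the normalization of $P_{01}(z)e_i(w_1)\cdots e_i(w_r)$. We claim that its value at $w_a=q^{-b_{ij}}q_i^{-2(a-1)}z$ is a power of $z$ times $\<\bar v|\cL(z)|v_{(r)}\>$, for some vector $v_{(r)}$ of weight $\omega_j-\alpha_j-r\alpha_i$.

To pass from $r$ to $r+1$, one multiplies by $e_i(w)$ and by a polynomial vanishing at the next point of the wheel, and evaluates at that point. This amounts to taking a residue. By (A), the residue is obtained by applying a combination of the $x^-_{i,n}$ to $v_{(r)}$. This proves the claim. For $r=1-a_{ij}$ the weight does not occur in $V_j$, so the wheel condition holds.

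The same argument with (B), (C), (D) shows that $\sbb$ is of type $+$, and that $\scc$ and $\sd$ are of type $-$. By (a), a normalized product of the $f_i^-$ is a constant times a product of the $k_i^-$ times the normalized product of the $\sbb_i$. The wheels of the two types are the same sets, so $f^-$ is of type $-$.
\end{proof}

\begin{thm}\label{induce}
Let $\Pi$ be a graded space with commuting annihilating fields $h_i^+$, commuting creating fields $h_i^-$, and fields $\su_i$ of type $-$. Assume that $h_i^+(\infty)h_i^-(0)=1$ and
\begin{gather}
h_i^+(z)h_j^-(w)\sim\frac{g_{ij}(\tau^2z/w)}{g_{ij}(z/\gamma^2w)}h_j^-(w)h_i^+(z),\notag\\
h_i^+(z)\su_j(w)\sim g_{ij}(z/w)^{-1}\su_j(w)h_i^+(z),\label{hu}\\
\su_i(z)h_j^-(w)\sim g_{ij}(z/\gamma^2w)^{-1}h_j^-(w)\su_i(z).\notag
\end{gather}
Then $\cM\otimes\Pi$ is a $\Uq$-module of level $\gamma$, with $E_i=e_i$, $\Psi_i^\pm=k_i^\pm h_i^\pm$ and
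$$F_i(z)=f_i^+(\gamma z)h_i^+(\gamma z)+\dot q_i^{-1}\su_i(\gamma z)-f_i^-(z/\gamma)h_i^-(z/\gamma).$$
\end{thm}

\begin{proof}
The relations \eqref{drin} are read off from Proposition \ref{rels} and \eqref{hu}. Each of the three summands of $F$ is of type $-$. Any two of them, taken in the order written, satisfy the hypothesis of Proposition \ref{known}(c). For the first and the third this uses $[\sbb_i,f_j^+]=0$, and the exchange factor is
$$g_{ij}(\tau^2\gamma^2z/w)^{-1}\cdot\frac{g_{ij}(\tau^2\gamma^2z/w)}{g_{ij}(z/w)}=g_{ij}(z/w)^{-1}.$$
Hence $F$ is of type $-$.
\end{proof}

\section{Deformed $\mathcal W$-algebras and the Whittaker model}

In this section we recall the definition of \cite{FR2} and then define the reduction.

Let $B_{ii}(q,t)=\dot q_i(q_it^{-1}+q_i^{-1}t)$, and let $B_{ij}(q,t)=q^{b_{ij}}-q^{-b_{ij}}$ for $i\ne j$. Consider the Heisenberg algebra with the two systems of generators $\mathbf a_i[m]$ and $\mathbf y_i[m]$, where
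\begin{align*}
[\mathbf a_i[m],\mathbf a_j[-m]]&=\tfrac1m(t^m-t^{-m})B_{ij}(q^m,t^m),\\
[\mathbf a_i[m],\mathbf y_j[-m]]&=\tfrac1m(t^m-t^{-m})(q_i^m-q_i^{-m})\delta_{ij}.
\end{align*}
On the Fock module $\pi_\mu$ we have $\mathbf a_i[0]=(\mu,\alpha_i)$ and $\mathbf y_i[0]=(\mu,\omega_i)$. Let $e^\alpha:\pi_\mu\to\pi_{\mu+\alpha}$ be the shift operator. In a normally ordered product it stands to the left of the zero modes. Set
\begin{gather*}
A_i(z)=t^2q_i^{-2}q^{2\mathbf a_i[0]}\no{\exp\sum_{m\ne0}\mathbf a_i[m]z^{-m}},\\
S_i(z)=e^{\alpha_i}z^{\mathbf a_i[0]/\varkappa}\no{\exp\Bigl(-\sum_{m\ne0}\frac{\mathbf a_i[m]z^{-m}}{t^m-t^{-m}}\Bigr)}.
\end{gather*}
Define $Y_i(z)$ like $A_i(z)$, with $\mathbf y_i$ in place of $\mathbf a_i$. Its constant prefactor is chosen so that $A_i(z)$ is the normally ordered product of $Y_i(zq_i/t)$, $Y_i(zt/q_i)$, and $|a_{ji}|$ factors $Y_j(zq^l)^{-1}$ for each $j\neq i$. Then
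\begin{gather}
S_i(zt)=t^{-2}q_i^2\no{A_i(z)S_i(z/t)},\label{diff}\\
S_i(y)Y_j(z)=\Bigl(\frac{y-q_iz}{y-q_i^{-1}z}\Bigr)^{\delta_{ij}}\no{S_i(y)Y_j(z)}.\notag
\end{gather}
In the opposite order, the same rational function appears, expanded at $y=0$.

Let $\Gamma=q^\Z t^\Z$. Let $\bH$ be the span of the normally ordered products of the fields $(z\partial_z)^nY_i(az)^{\pm1}$ with $a\in\Gamma$.

\begin{de}
Let $\bW^-\subset\bH$ consist of the fields that commute with all the operators $\Res_yS_i(y):\pi_0\to\pi_{\alpha_i}$. The algebra $\bW_{q,t}(\g)$ of \cite{FR2} consists of the fields in $\bW^-$ that also commute with the residues of a second family $S_i^+$ of screening currents.
\end{de}

We will see in Proposition \ref{second} that the two spaces coincide.

A field is determined by its value at $z=1$, so we usually set $z=1$. Normally ordered products correspond to products of commuting symbols. In this way $\bH$ is a commutative algebra, graded by weights. A \emph{local distribution} in $y_1,\dots,y_n$ is a finite sum of derivatives of products $\prod\delta(y_k/a_k)$, with $a_k\in\Gamma$ and coefficients in $\bH$.

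Choose $n_i\in\{0,1\}$ with $n_i\ne n_j$ for adjacent nodes, and put $\sigma_i(y)=S_i(t^{n_i}y)$. For $m\in\bH$ define $\sY_i(y)m$ by $\sigma_i(y)m=\no{\sigma_i(y)\,\sY_i(y)m}$. It is rational in $y$, and
$$[\sigma_i(y),m]=\no{\sigma_i(y)\{\sY_i(y)\}m}.$$

\begin{lem}\label{total}
If $T_0\in\bH$ commutes with $\Res\sigma_i$ on $\pi_0$, then there is a local distribution $\xi$ such that $\Xi(y)=\no{\sigma_i(y)\xi(y)}$ satisfies
\begin{equation}\label{first}
\Xi(y)-p^{-1}\Xi(y/p)=[\sigma_i(y),T_0].
\end{equation}
\end{lem}

\begin{proof}
Expressions like the left side of \eqref{first} have residue zero. By \eqref{diff}, after subtracting one of them from the right side we may assume that the remainder is supported on a set of representatives of $\Gamma/p^\Z$. Its residue is a finite sum $\sum\no{\partial^n\sigma_i(a)\,m_{a,n}}$ with $m_{a,n}\in\bH$. This sum is zero, and we must show that all $m_{a,n}$ vanish.

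In the logarithms of the $Y_j(a)$ and in their derivatives, the coefficient of $\mathbf y_i[m]$ is an exponential polynomial in $m$, that is, an element of $\C[m][\Gamma]$. In $\log S_i(a)$ this coefficient is
$$-a^{-m}\,\frac{q_i^mt^{-m}+q_i^{-m}t^m}{t^m-t^{-m}}.$$
The numerator and denominator are coprime in $\C[m][\Gamma]$. Hence the series $\partial^n\log\sigma_i(a)$, for $n\ge0$ and $a$ in distinct $p$-orbits, are linearly independent modulo those coming from $\bH$. So the symbols $\sigma_i(a)$ and their derivatives are linearly independent over $\bH$.
\end{proof}

Next let $\pi'$ be the Fock space of a second Heisenberg algebra, with
$$[h_{i,m},h_{j,-m}]=\tfrac1m(q^{mb_{ij}}-q^{-mb_{ij}})\tau^{-2m}(1-p^m)\qquad(m>0).$$
Choose $c_i$ with $c_i^2=\nu_iq_i^2p$, and put $K_i=c_iq^{-\mathbf a_i[0]}$. On $\Pi=\bigoplus_\mu\pi'\otimes\pi_\mu$ define
\begin{gather*}
h_i^\pm(z)=K_i^{\pm1}\exp\sum_{m>0}h_{i,\pm m}z^{\mp m},\qquad \su_i(z)=\sv_i(z)\,\sigma_i(z)z^{-\mathbf a_i[0]/\varkappa},\\
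\sv_i(z)=\exp\Bigl(-\sum_{m>0}\frac{\tau^{2m}h_{i,-m}}{1-p^m}z^m\Bigr)\exp\Bigl(-\sum_{m>0}\frac{p^mh_{i,m}}{1-p^m}z^{-m}\Bigr).
\end{gather*}

\begin{lem}\label{cox}
These fields satisfy the hypotheses of Theorem \ref{induce}. We have
$$\su_i(z)\su_j(w)=\kappa_{ij}^+(z/w)\no{\su_i(z)\su_j(w)},$$
where, up to powers of $q$, $\kappa_{ii}=\zeta_{ii}^{-1}$, $\kappa_{ij}=g_{ij}^{-1}$ if $n_j=n_i+1$, and $\kappa_{ij}=1$ otherwise.
\end{lem}

\begin{proof}
The relations \eqref{hu} follow directly from the definitions. The oscillator contraction of $\su_i(z)$ with $\su_j(w)$ is $\exp\sum_{m>0}\frac1mC_{ij}(q^m,t^m)(w/z)^m$, where
$$C_{ij}(q,t)=\frac{t^{-1}(q^{b_{ij}}-q^{-b_{ij}})-t^{n_j-n_i}B_{ij}(q,t)}{t-t^{-1}}.$$
This equals $q_i^{-2}-1$ for $i=j$, equals $q^{-b_{ij}}-q^{b_{ij}}$ for $n_j=n_i+1$, and is zero otherwise. The zero modes contribute the factor $q^{n_ib_{ij}}$. Thus $\kappa_{ij}(x)=g_{ij}(x)^{-1}\kappa_{ji}(1/x)$, which gives \eqref{quad}.

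For adjacent $i$ and $j$, the normalization of $\su_j(z)\su_i(w_1)\cdots\su_i(w_m)$ is divisible by $\prod_a(w_a-q^{\pm b_{ij}}z)$ for one choice of sign. Both $q^{b_{ij}}z$ and $q^{-b_{ij}}z$ occur in the wheel, so the wheel condition holds. For non-adjacent nodes the fields commute.
\end{proof}

\begin{de}
The \emph{Whittaker model} is the $\Uq$-module $\mathbb W=\cM\otimes\Pi$ of level $\gamma$. A \emph{local field} on it is a finite sum $\bT=\sum X(z)\otimes Z(z)$. Here $X$ is an arbitrary field on $\cM$, and $Z$ is a normally ordered product of derivatives of $Y_i(az)^{\pm1}$, $h_i^+(az)^{\pm1}$, $h_i^-(az)^{\pm1}$ and $\su_i(az)$, with $a\in\Gamma$. We write $\bT=\sum_{\beta\ge0}\bT_\beta$, where $\bT_\beta$ shifts $\mu$ by $\beta$. The \emph{Drinfeld--Sokolov reduction} $\bW^{\rm DS}$ is the space of local fields that commute with $\Uq$. The \emph{Miura map} is $\bT\mapsto\bT_0$.
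\end{de}

\begin{rem}
The currents $E_i,F_i,\Psi_i^\pm$ are themselves local fields. By \cite[Theorem 5.4]{Li} they generate a weak quantum vertex algebra, with $\mathbb W$ as a $\phi$-coordinated quasi module for $\phi(x,z)=xe^z$. The space $\bW^{\rm DS}$ is the commutant of that algebra among local fields.
\end{rem}

If we omit the $\su_i$, Theorem \ref{induce} makes $W_\mu=\cM\otimes\pi'$, with $K_i=c_iq^{-(\mu,\alpha_i)}$, a $\Uq$-module. We call $\mu$ \emph{generic} if it lies outside a suitable countable union of hypersurfaces.

\begin{lem}\label{verma}
For generic $\mu$, the $W_{\mu+\beta}$, with $\beta$ in the root lattice, are pairwise non-isomorphic irreducible Verma modules.
\end{lem}

\begin{proof}
The operator $N_k$ contributes the weight $-\beta_k$, and the $\beta_k$ run over the positive roots. So $W_\mu$ has the character of a Verma module, and its vacuum is a highest weight vector.

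Suppose that this Verma module has a singular vector at depth $\beta+n\delta$. The quantum Casimir operator \cite[6.1]{Lu} then forces $q^{2(\mu,\beta)}p^{\pm n}$ to equal a constant depending only on $\beta$, which is $1$ for $\beta=0$. For generic $\mu$ this gives $\beta=0$, and then $n=0$. So the Verma module is irreducible and equals $W_\mu$. The highest weights of the $W_{\mu+\beta}$ are distinct.
\end{proof}

\section{The reduction theorem}

In this section we prove our main result.

\begin{thm}\label{main}
For every simple Lie algebra $\g$, the Miura map is an isomorphism from $\bW^{\rm DS}$ onto $\bW_{q,t}(\g)$. It induces an isomorphism between the associative algebras generated by the modes of these fields.
\end{thm}

We first turn commutation with $\Uq$ into an equation on $\cA$. Call a linear map $T:\tilde\cA\to\bH$ \emph{local} if $T(r)$ is a local distribution for every word
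$$r=x_{i_1}(y_1)\cdots x_{i_n}(y_n).$$
Put $\sw_i(y)=\su_i(y)h_i^+(y)^{-1}$ and
$$\hat T(r)=\no{\sw_{i_1}(y_1)\cdots\sw_{i_n}(y_n)T(r)}.$$
The ideal $\mathcal I$ is stable under multiplication by color-symmetric Laurent polynomials, and the symbol of $\prod\sw$ is invertible. So $T$ vanishes on $\mathcal I$ if and only if $\hat T$ does.

By Propositions \ref{known} and \ref{rels}, the matrix elements of
$$\sR_\beta=\prod_{a<b}\zeta_{i_ai_b}(w_a/w_b)\,s_{i_1}(w_1)\cdots s_{i_n}(w_n),\qquad\beta=\sum\alpha_{i_a},$$
lie in $\cA_\beta$. Suppose that $T$ is local and vanishes on $\mathcal I$. Then $\hat T$ factors through a finite-dimensional quotient of $\cA_\beta$, and applying it to these matrix elements defines a local field $\hat T(\sR_\beta)$.

\begin{lem}\label{crit}
Let $T$ be local and vanish on $\mathcal I$ and on all long words. Then $\bT=\sum_\beta\hat T(\sR_\beta)$ lies in $\bW^{\rm DS}$, provided that for all $r$ and $j$
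\begin{equation}\label{G}
\hat T(rx_j(y))h_j^+(y)+\hat T(r)\su_j(y)=\nu_jh_j^-(y/\gamma^2)\hat T(x_j(y/p)r)+\su_j(y)\hat T(r).
\end{equation}
For $r=1$ this is \eqref{first}, with $T_0=T(1)$ and $\xi(y)=T(x_j(y))$.
\end{lem}

\begin{proof}
The fields $s_i$ commute with the $E_j$. The exchange factors of $k^\pm$ with $s$ are inverse to those of $h^\pm$ with $\sw$. So $\bT$ commutes with $E_j$ and $\Psi_j^\pm$.

Let $Z$ be a normally ordered product of the $\sw_{i_a}(w_a)$ and an element of $\bH$. Let $s^{\hat a}$ denote $s_{i_1}(w_1)\cdots s_{i_n}(w_n)$ with the $a$th factor omitted. By \eqref{sf} and \eqref{sb}, the commutators of $s_{i_1}(w_1)\cdots s_{i_n}(w_n)Z$ with $f_j^+(y)h_j^+(y)$ and with $\Psi_j^-(y')\sbb_j(y')$ are
\begin{gather*}
\dot q_j^{-1}\sum_{i_a=j}\delta(y/w_a)\prod_{b>a}g_{i_bj}(w_b/w_a)\,s^{\hat a}Z\,h_j^+(y),\\
\dot q_j^{-1}\nu_jh_j^-(y')\sum_{i_a=j}\delta(y'/\tau^2w_a)\prod_{b<a}g_{ji_b}(w_a/w_b)\,s^{\hat a}Z.
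\end{gather*}
Multiply by $\prod\zeta$ and use $g_{ij}(x)=\zeta_{ij}(x)/\zeta_{ji}(1/x)$. The two sums become the shuffle products $\sR_{\beta-\alpha_j}x_j(y)$ and $x_j(y'/\tau^2)\sR_{\beta-\alpha_j}$. Taking $y=\gamma z$ and $y'=z/\gamma$, we see that \eqref{G} implies $[F_j(z),\bT]=0$.

For the last assertion, write $\mu_j=\mathbf a_j[0]/\varkappa$. The definitions give
\begin{align*}
\hat T(x_j(y))h_j^+(y)&=\sv_j(y)\,\Xi(y)y^{-\mu_j},\\
h_j^-(y/\gamma^2)\hat T(x_j(y/p))&=q_j^2c_j^{-2}\,\sv_j(y)\,\Xi(y/p)y^{-\mu_j}.
\end{align*}
By the choice of $c_j$ we have $\nu_jq_j^2c_j^{-2}=p^{-1}$, and \eqref{first} follows.
\end{proof}

We now bring all terms of \eqref{G} to normal order and cancel the symbol of $\su_j(y)\prod\sw$. By \eqref{diff} and Lemma \ref{cox}, equation \eqref{G} is equivalent to the case $\varepsilon=1$ of
\begin{align}
T(rx_j(y))={}&\varepsilon\,C_{j,\beta}\,A_j(t^{n_j+1}y)\,T(x_j(y/p)r)\notag\\
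&+\Bigl\{\sY_j(y)\prod_{b=1}^n\kappa_{ji_b}(y/y_b)\Bigr\}T(r).\label{rec}
\end{align}
Here $r$ is a word of weight $\beta$, and the $C_{j,\beta}$ are nonzero constants. Treat $\varepsilon$ as a formal variable. For any $T_0\in\bH$, equation \eqref{rec} determines recursively a unique series $T^\varepsilon=\sum_{k\ge0}\varepsilon^kT^{(k)}$ of local maps with $T^\varepsilon(1)=T_0$.

\begin{lem}\label{descend}
Every $T^{(k)}$ vanishes on $\mathcal I$.
\end{lem}

\begin{proof}
The map $\hat T=\hat T^\varepsilon$ satisfies \eqref{G} with $\nu_j$ replaced by $\varepsilon\nu_j$. Write this equation as $\mathsf P_j(y)\hat T=\mathsf Q_j(y)\hat T$, where $\mathsf P$ and $\mathsf Q$ are the operations on $\hat T$ given by its two sides. The $\mathsf P$'s commute with the $\mathsf Q$'s, so
\begin{equation}\label{PQ}
\mathsf P_{i_1}(y_1)\cdots\mathsf P_{i_n}(y_n)\hat T=\mathsf Q_{i_n}(y_n)\cdots\mathsf Q_{i_1}(y_1)\hat T.
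\end{equation}

The operation $\mathsf P_j$ is dual to the sum of two currents on $\tilde\cA\otimes\Pi$. The first is right multiplication by $x_j(y)$ tensored with $h_j^+(y)$, and the second is $\su_j(y)$. On $\cA\otimes\Pi$ this sum is of type $-$, by \eqref{hu} and Proposition \ref{known}(c). The same holds for $\mathsf Q_j$, with left multiplication, $h^-_j$ and the graded dual of $\Pi$.

Assume that $\hat T$ vanishes on $\mathcal I$ in lengths less than $n$. Take the linear combination of the identities \eqref{PQ} corresponding to an element $\rho\in\mathcal I_\beta$ of length $n$, and evaluate it at $r=1$. By the previous paragraph, $\hat T$ is applied only to elements of $\mathcal I$, so all terms involving shorter words vanish.

On the left there remains $\no{T^\varepsilon(\rho\prod_a\su_{i_a}(w_a))}$. On the right there remains $\varepsilon^n$ times an expression linear in the restriction of $T^\varepsilon$ to $\mathcal I_\beta$. The symbol of $\prod\su$ is invertible and has coefficients in $\Sym_\beta$. Induction on the order in $\varepsilon$ now shows that $T^\varepsilon$ vanishes on $\mathcal I_\beta$.
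\end{proof}

\begin{lem}\label{finite}
If $T_0\in\bW^-$, then $T=\sum_kT^{(k)}$, summed at each point of the support, is local. It vanishes on $\mathcal I$ and on all long words, and it satisfies \eqref{G}.
\end{lem}

\begin{proof}
Define the \emph{altitude} of $q^at^b$ to be $-b/2$, so that multiplication by $p$ raises it by one. The poles of $\kappa_{ji}(y/y')$ have the altitude of $y'$. The poles of $\sY_i(y)$ caused by a factor $A_j(t^{n_j+1}y')$ have the altitude of $y'$ or of $y'/p$.

Let $M_0$ be a lower bound for the altitudes of the $t^{-n_i}a$ such that $Y_i(a)$ occurs in $T_0$. By induction from \eqref{rec}, every coordinate of a support point of $T^{(k)}$ has altitude at least $M_0$. Moreover, in length $n$ the total altitude of such a point is at least $nM_0+k$. So only finitely many $k$ contribute at each point, and $T$ is defined pointwise. It satisfies \eqref{rec} with $\varepsilon=1$. Its local parts vanish on $\mathcal I$, because $\mathcal I_\beta$ is a $\Sym_\beta$-module.

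In length one, \eqref{rec} has only one solution whose altitudes are bounded below. By Lemma \ref{total} that solution has finite support. So there is an $M$ such that all $T(x_j(y))$ vanish at altitudes $\ge M$.

We claim that $T$ vanishes at every point $(a_1,\dots,a_n)$ having a coordinate of altitude $\ge M$. We use induction on $n\ge2$ and on the total altitude. Suppose first that one of $a_1,\dots,a_{n-1}$ has altitude $\ge M$. The right side of \eqref{rec} involves only the points $(a_n/p,a_1,\dots,a_{n-1})$ and $(a_1,\dots,a_{n-1})$, and $T$ vanishes at both by induction. Otherwise $a_{n-1}$ and $a_n$ have different altitudes, so their ratio is not a power of $q$. By \eqref{quad} we may then interchange the last two letters at the cost of an invertible factor. This brings us back to the first case and proves the claim.

The claim bounds the total altitude in each length, and hence bounds the orders $k$ that contribute. So $T$ is local.

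Finally, let $H_0$ and $H$ be the least and greatest heights of the weights occurring in $T_0$. Multiplication by $A_j$ raises the height by one, and $\sY_j$ preserves it. By \eqref{rec}, all values of $T$ have height at least $H_0$. On the other hand, we can solve \eqref{rec} for $T(x_j(y/p)r)$, which introduces a factor $A_j^{-1}$. Using induction on $n$ and descending induction on the total altitude, we find that the values in length $n$ have height at most $H-n$. Therefore $T$ vanishes in lengths $n>H-H_0$.
\end{proof}

\begin{prop}\label{second}
We have $\bW^-=\bW_{q,t}(\g)$.
\end{prop}

\begin{proof}
Fix $i$, and let $T_0\ne0$ commute with $\Res S_i$. We show that it commutes with $\Res S_i^+$. Grade $\bH$ by the total exponent of $Y_i$, and let $m_0$ be the lowest component of $T_0$, of degree $-N$. Lemma \ref{finite} applies to words in the single letter $i$, with this grading in place of the height. So $T$ vanishes on all long words in that letter.

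We have
$$\sY_i^+(y)=\exp\sum_{k>0}\frac{1-q_i^{-2k}}k\,\mathsf p_ky^{-k},$$
where the $\mathsf p_k$ are commuting derivations of $\bH$ that multiply $Y_i(a)^{-1}$ by $(q_it^{-n_i}a)^k$. Regard them as power sums, and let $\mathsf e_n$ be the corresponding elementary symmetric functions.

The degree $-N$ part of $T(x_i(y_1)\cdots x_i(y_n))$ comes from the last term of \eqref{rec} alone. By the formula for Hall--Littlewood functions in \cite[III, (2.15)]{Ma}, its coefficient of $(y_1\cdots y_n)^{-1}$ is a nonzero multiple of $\mathsf e_nm_0$. So $\sum_n(-y)^{-n}\mathsf e_nm_0$ is a polynomial in $y^{-1}$. It is also a rational function which is $O(y^{-N})$ at $y=0$. Hence $N\ge0$, and $\mathsf e_nm_0=0$ for $n>N$.

Thus the $Y_i$-part of $m_0$, viewed as a functional of finite order on symmetric functions, factors through symmetric polynomials in $N$ variables. That is, $m_0$ is a linear combination of derivatives in $a_1,\dots,a_N$ of fields
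$$\no{Y_i(a_1)^{-1}\cdots Y_i(a_N)^{-1}m'},$$
with $m'$ free of $Y_i$.

The field $\Lambda(a)=Y_i(a)^{-1}+\no{Y_i(a)^{-1}A_i(aq_i/t)}$ commutes with both screening operators at node $i$. This is the rank one computation of \cite{FR2}. The fields $Y_j$ with $j\ne i$ also commute with both. Divide the operator product $\Lambda(a_1)\cdots\Lambda(a_N)m'$ by the contraction of its lowest term. The result is a sum of normally ordered monomials with rational coefficients. Its iterated Laurent coefficients at any point of $\Gamma^N$ lie in $\bH$ and commute with both screening operators.

A suitable combination of these coefficients has lowest component $m_0$. Subtracting it from $T_0$ raises the lowest degree. That degree can never be positive, so after finitely many steps we reach zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\bT\ne0$ lie in $\bW^{\rm DS}$, and let $\beta$ be minimal with $\bT_\beta\ne0$. Take matrix elements of $\bT_\beta$ in the factors $\pi_\mu$ and $\pi_{\mu+\beta}$. These are homomorphisms $W_\mu\to W_{\mu+\beta}$, and they depend analytically on $\mu$. By Lemma \ref{verma} we must have $\beta=0$. So the Miura map is injective. The same argument applies to any polynomial in the modes of such fields. The Miura map respects operator products, because all $\beta$ are nonnegative. It remains to find the image.

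For generic $\mu$, Schur's lemma shows that $\bT_0$ acts as the identity on $\cM\otimes\pi'$. Distinct differential monomials in the $h_i^\pm$ have linearly independent symbols, so $\bT_0$ is an element $T_0\in\bH$.

The component $\bT_{\alpha_j}$ commutes with the $E_i$, the $\Psi_i^\pm$, and the $F_i$ with $i\ne j$, all acting as on the modules $W_\mu$. Its commutator with $F_j$ is prescribed by $T_0$. For generic $\mu$ these conditions determine it uniquely, by Lemma \ref{verma}.

For such $\mu$, equation \eqref{first} can be solved mode by mode on $\pi_\mu$. The computation of Lemma \ref{crit} for $r=1$ does not use the locality of $\Xi$. Hence $\bT_{\alpha_j}$ is the constant term in $y$ of
$$\Sigma(y)\otimes\Xi(y)y^{-\mu_j}K_j^{-1},\qquad \Sigma(y)=s_j(y)\sv_j(y)\exp\Bigl(-\sum_{m>0}h_{j,m}y^{-m}\Bigr).$$
The coefficient of $y^{\mu_j-1}$ in $\Xi(y)$ is that of $[\sigma_j(y),T_0]$ divided by $1-p^{-\mu_j}$. It is paired with the coefficient of $y$ in $\Sigma(y)$. The latter does not depend on $\mu$, and it is nonzero because its commutator with $F_j$ is nonzero for generic $\mu$. The matrix elements of $\bT_{\alpha_j}$ are entire functions of $\mu$. Letting $\mu\to0$, we conclude that $T_0$ commutes with $\Res\sigma_j$ on $\pi_0$. Thus $T_0\in\bW^-$.

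Conversely, let $T_0\in\bW^-$. Lemmas \ref{finite} and \ref{crit} give a field $\bT\in\bW^{\rm DS}$ with $\bT_0=T_0$. So the image is $\bW^-$, which equals $\bW_{q,t}(\g)$ by Proposition \ref{second}.
\end{proof}

The theorem yields a reduction functor on modules. Let $\widehat{\mathbb W}_\mu$ be the completion, in each degree, of $\bigoplus_{\beta\ge0}\cM\otimes\pi'\otimes\pi_{\mu+\beta}$.

\begin{coro}
For every $\Uq$-module $M$ of level $\gamma$, the modes of $\bW_{q,t}(\g)$ act on $\Hom_{\Uq}(M,\widehat{\mathbb W}_\mu)$, functorially in $M$. For generic $\mu$, this functor sends the Verma module $W_\mu$ to the Fock module $\pi_\mu$.
\end{coro}

\begin{proof}
The first assertion is immediate from Theorem \ref{main}. The module $\widehat{\mathbb W}_\mu$ is filtered, with quotients $W_{\mu+\beta}\otimes\pi_{\mu+\beta}$. For generic $\mu$, the quantum Casimir operator has disjoint sets of eigenvalues on these quotients, so the filtration splits. By Lemma \ref{verma}, projection to the quotient with $\beta=0$ identifies the space of homomorphisms with $\pi_\mu$. Under this identification $\bT$ acts as $\bT_0$.
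\end{proof}

\begin{example}
Let $\g=\mathfrak{sl}_2$ and $n_1=0$. The deformed Virasoro current of \cite{SKAO} is $T_0=Y(z)+Y(zq^{-2}t^2)^{-1}$. The recursion \eqref{rec} stops after one step. With $y=zq^{-1}t^2$, it gives the field
$$\bT=T_0+(1-q^{-2})\,s(y)\,\no{\sw(y)Y(zq^{-2}t^2)^{-1}},$$
which commutes with $U_q(\widehat{\mathfrak{sl}}_2)$ on the Whittaker model.
\end{example}

\end{document}
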